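\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cc}{\mathbf{c}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1.} \textit{#2}\par\smallskip}

\begin{document}

\title[A sharp bound in terms of the Morse index]{A sharp bound in terms of the Morse index for solutions to supercritical elliptic problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

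\begin{abstract}
We prove the estimate $\|u\|_{L^\infty}\le C^{1+\ind(u)}$ for solutions of semilinear Dirichlet problems with a general supercritical nonlinearity $f$, where $\ind(u)$ is the Morse index. For nonnegative solutions in dimensions $3\le n\le 9$, it holds in every bounded $C^{1,1}$ domain, for Lipschitz coefficients, and with no assumption on $f\in C^1$ besides supercriticality. It also holds for sign-changing solutions under a standard condition on $f'$ and with smoother data, and for $n\ge10$ when $f$ grows below the Joseph--Lundgren exponent. The exponential dependence on the index is optimal. For general nonlinearities, a bound was previously known from work of Figalli and Zhang, with no rate, for positive solutions when both $f$ and the domain are convex.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be a bounded domain, with $n\ge3$, and let $f\in C^1(\R)$. We study solutions $u\in H^1_0(\Omega)\cap L^\infty(\Omega)$ of
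\begin{equation}\label{pb}
\left\{
\begin{array}{cl}
-\dv(A(x)\nabla u)=f(u)&\text{ in }\Omega\\
u=0&\text{ on }\partial\Omega,
\end{array}
\right.
\end{equation}
where $A(x)$ is symmetric and uniformly elliptic. Writing $|z|_A^2=A(x)z\cdot z$, the second variation of the energy at $u$ is
\[
Q(\varphi)=\int_\Omega\big(|\nabla\varphi|_A^2-f'(u)\varphi^2\big)\,dx .
\]
The \emph{Morse index} $\ind(u)$ is the largest dimension of a subspace of $H^1_0(\Omega)$ on which $Q$ is negative definite. We call $u$ \emph{stable} in an open set $O\subset\Omega$ if $Q\ge0$ on $H^1_0(O)$.

This article addresses the question of whether the Morse index controls the size of $u$ when $f$ is supercritical and has no prescribed asymptotic profile. We answer it affirmatively, without convexity assumptions on $f$ or $\Omega$. We also find the optimal form of the control: $\ind(u)$ grows at least like $\log\|u\|_{L^\infty}$. To our knowledge, this rate is new even for the Laplacian with a power nonlinearity.

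Our starting point is the boundary energy estimate of Erneta~\cite{Erneta} for stable solutions, which builds on the work of Cabr\'e, Figalli, Ros-Oton, and Serra~\cite{CFRS}. Its central idea is to test stability with the modulus of the gradient, measured with frozen coefficients, minus a normal derivative. This function vanishes on the boundary and eliminates $f$. The errors it creates involve only one derivative of the coefficients, and they can be absorbed by an estimate for $|\nabla u||D^2u|$ in $L^1$. We adapt this idea and use it on the annuli where a solution of finite index is stable.

The question goes back to Bahri and Lions~\cite{BL}. For nonlinearities asymptotic to a subcritical power, they showed that a sequence of solutions is bounded exactly when its Morse indices are. Yang~\cite{Yang} obtained explicit polynomial bounds for a wider subcritical class; see also~\cite{HHM}. In the supercritical range, qualitative results were proved by Farina~\cite{Farina} and Dancer~\cite{Dancer} for power nonlinearities below the Joseph--Lundgren exponent, and by Dancer and Farina~\cite{DaF} for exponential ones when $3\le n\le 9$. These proofs combine blow-up with Liouville theorems, so they need a model equation in the limit and give no rate.

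For general $f$, the case of index zero is the regularity problem for stable solutions. It was solved in the optimal range $n\le9$ in~\cite{CFRS}, and in $C^{1,1}$ domains in~\cite{Erneta,Erneta2}, for nonnegative, nondecreasing, convex nonlinearities. Huang, Zhou, and Zou~\cite{HZZ} have recently obtained the interior estimate with no sign condition on $f$. The closest result to ours is due to Figalli and Zhang~\cite{FZ}. For the Laplacian and $3\le n\le 9$, they proved that positive solutions of bounded index are uniformly bounded, provided that $\Omega$ is convex and that $f$ is positive, nondecreasing, convex, and satisfies~\eqref{super} below. They argue by compactness, and they treat the boundary by moving planes. This left open the cases of nonconvex domains, nonconvex nonlinearities, and sign-changing solutions, as well as the dependence of the bound on the index. A recent account of the subject can be found in~\cite{MB}.

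\subsection{Main results}
We assume that $c_0|z|^2\le|z|_A^2\le C_0|z|^2$ for positive constants $c_0$ and $C_0$. Let $F(t)=\int_0^tf$. Our supercriticality condition is
\begin{equation}\label{super}
tf(t)\ge qF(t)>0\quad\text{for }|t|\ge t_0,\qquad\text{where } q>\frac{2n}{n-2}\text{ and }t_0>0 .
\end{equation}
We fix $K$ such that $|f|,|f'|\le K$ in $[-t_0,t_0]$ and $F(\pm t_0)\ge1/K$. We consider two settings, one for nonnegative solutions and one for solutions of arbitrary sign:
\begin{itemize}
\item[(P)] $\Omega$ is of class $C^{1,1}$, $A\in C^{0,1}(\overline\Omega)$, and $u\ge0$.
\item[(S)] $\Omega$ is of class $C^{2,1}$, $A\in C^{1,1}(\overline\Omega)$, and for some $\mu>0$
\begin{equation}\label{H1}
t^2f'(t)\ge(1+\mu)\,tf(t)\quad\text{for }|t|\ge t_0 .
\end{equation}
\end{itemize}
In case (P), all conditions on $f$ refer only to $t\ge0$. Condition~\eqref{H1} is the superlinearity assumption used in the subcritical theory~\cite{Yang,HHM}.

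In dimensions $n\ge10$ we also need an upper bound on $f$. Set $\vartheta_n=n-4-2\sqrt{n-1}$, and let $p_{JL}=1+4/\vartheta_n$ be the Joseph--Lundgren exponent, with $p_{JL}=\infty$ for $n=10$. The assumption is
\begin{equation}\label{growth}
|f(t)|\le K(1+|t|)^p\quad\text{for some }1<p<p_{JL}.
\end{equation}

A constant is called \emph{structural} if it depends only on $n$, $\Omega$, $c_0$, $C_0$, the norm of $A$ in the space indicated above, $q$, $t_0$, $K$, and on $\mu$ and $p$ when these are present.

\begin{theorem}\label{thm:main}
Let $n\ge3$ and let $f\in C^1(\R)$ satisfy~\eqref{super}. If $n\ge10$, assume also~\eqref{growth}. Let $u\in H^1_0(\Omega)\cap L^\infty(\Omega)$ solve~\eqref{pb}, and assume either {\rm(P)} or {\rm(S)}.

Then
\begin{equation}\label{main}
\|u\|_{L^\infty(\Omega)}\le C^{\,1+\ind(u)},
\end{equation}
where $C$ is a structural constant.
\end{theorem}

Conversely, a bound on $u$ gives a bound on $f'(u)$, and hence on the index. Since the constant in~\eqref{main} is structural, we obtain the following Bahri--Lions theorem for Gelfand-type problems.

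\begin{corollary}
Under the assumptions of Theorem~\ref{thm:main}, let $u_j$ solve~\eqref{pb} with nonlinearity $\lambda_jf$, where $\lambda_j$ stays in a compact subset of $(0,\infty)$. Then $(u_j)$ is bounded in $L^\infty(\Omega)$ if and only if $(\ind(u_j))$ is bounded.
\end{corollary}

\begin{remark}
The exponential rate in~\eqref{main} cannot be improved. Let $A=I$, $\Omega=B_1$, and $p>\frac{n+2}{n-2}$, with $p<p_{JL}$ if $n\ge10$. By Joseph and Lundgren~\cite{JL}, there is $\lambda>0$ for which the problem with $f(t)=\lambda(1+t)^p$ has positive radially decreasing solutions $u_j$ with $u_j(0)\to\infty$. Integrating the equation gives $-u_j'(r)\ge\lambda r(1+u_j(r))^p/n$, and hence $(1+u_j)^{p-1}\le Cr^{-2}$. The Cwikel--Lieb--Rozenblum inequality~\cite{Cwikel} then yields, for large $j$,
\[
\ind(u_j)\le C\int_{B_1}f'(u_j)^{n/2}\le C\int_{B_1}\min\big\{|x|^{-2},u_j(0)^{p-1}\big\}^{n/2}\le C\log u_j(0).
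\]
\end{remark}

\begin{remark}
Both growth thresholds are optimal for an estimate with structural constants. Take $\Omega=B_1$ and either $f=\lambda e^t$ with $n\ge10$, or $f=\lambda(1+t)^p$ with $n\ge11$ and $p\ge p_{JL}$. The minimal solutions are then stable, and they blow up as $\lambda$ tends to the extremal parameter~\cite{JL}. At the other end, for $n\ge4$ the ground states for $f=\lambda t+t^{\frac{n+2}{n-2}}$ found in~\cite{BN} have index one and blow up as $\lambda\downarrow0$. These nonlinearities satisfy~\eqref{super} uniformly for any $q<\frac{2n}{n-2}$.

We do not know whether~\eqref{H1}, or the additional derivative of the data in (S), is necessary for sign-changing solutions.
\end{remark}

The first step towards Theorem~\ref{thm:main} is an energy estimate. It holds in all dimensions, with no upper bound on $f$.

\begin{theorem}\label{thm:energy}
Let $n\ge3$ and let $f\in C^1(\R)$ satisfy~\eqref{super}. Let $u\in H^1_0(\Omega)\cap L^\infty(\Omega)$ solve~\eqref{pb}, and assume either {\rm(P)} or {\rm(S)}.

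Then
\[
\|\nabla u\|_{L^2(\Omega)}\le C\big(1+\ind(u)\big)^{\frac q{q-2}},
\]
where $C$ is a structural constant.
\end{theorem}

To pass from the energy to pointwise values, we split a punctured ball around any point into at most $2\ind(u)+1$ annuli in which $u$ is stable. For $n\le9$, we show that the scale-invariant $H^1$ norm of $u$ increases at most by a fixed factor across each of them, however large the ratio of its radii may be. Stability alone cannot give this, as the fundamental solution shows. What it gives is that the influence of the inner end of the annulus decays at a definite rate. The Pohozaev identity and~\eqref{super} then allow us to absorb that contribution.

Several ingredients of this scheme have appeared before. The Pohozaev identity is combined with stability on annuli in~\cite{Yang} for subcritical problems and in~\cite{FZ} for supercritical ones. The test function $x\cdot\nabla u$, and the comparison of the full gradient with the radial derivative, come from~\cite{CFRS}; see~\cite{Erneta2} for variable coefficients. Piecewise power weights were used by Dupaigne and Farina~\cite{DuF}, following Villegas, for solutions that are stable outside a compact set.

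Both theorems rely on the following Hessian estimates. Here $D$ is either $\R^n$ or a translate of $\R^n_+=\{x_n>0\}$. We set $\kappa=0$ in the first case and $\kappa=1$ in the second.

\begin{theorem}\label{thm:hess}
Let $U'\Subset U$ be open balls or annuli, let $A$ be Lipschitz and uniformly elliptic, and let $f\in C^1(\R)$ and $\sigma\ge0$. Let $u\in W^{2,2}(D\cap U)\cap C^1(\overline{D\cap U})$ be a stable solution of $-\dv(A\nabla u)=f(u)$ in $D\cap U$, with $u=0$ on $\partial D\cap U$.
\begin{itemize}
\item[\rm(i)] If $u\ge0$ and $f(u)\ge-\sigma$, then
\[
\int_{D\cap U'}|\nabla u||D^2u|\le C\int_{D\cap U}\big(|\nabla u|^2+\kappa|F(u)|+\sigma^2\big).
\]
\item[\rm(ii)] Suppose that $D=\R^n$, that $f'\ge-K$, and that $f(t)\ge f(s)-\sigma$ whenever $t\ge s$. Then, for every $h>0$,
\[
\int_{U'}|\nabla u||D^2u|+\int_{U'\cap\{|\nabla u|\le h\}}|D^2u|^2\le C\int_U\big(|\nabla u|^2+\sigma^2+h^2\big).
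\]
\end{itemize}
The constant $C$ depends only on $n$, $U'$, $U$, $c_0$, $C_0$, $\|DA\|_{L^\infty}$, and, in {\rm(ii)}, on $K$.
\end{theorem}

Part (i) is a variant of the Hessian estimate in~\cite{Erneta}, and it uses the same test function $|\nabla u|-\kappa u_n$. We include a proof because $f$ is not monotone here and $u$ need not have third derivatives. In part (ii) the equation has no sign, so the argument of~\cite{CFRS,Erneta} no longer controls the second derivative in the direction of $\nabla u$. We recover this control by replacing $|\nabla u|$ with its maximum with a suitable function of $u$.

\subsection{Outline of the article}
We prove Theorem~\ref{thm:hess} in Section~\ref{sec:hess} and Theorem~\ref{thm:energy} in Section~\ref{sec:energy}. Section~\ref{sec:annuli} contains the estimate across stable annuli, from which we deduce Theorem~\ref{thm:main} in Section~\ref{sec:final}. Two known tools are stated in Appendix~\ref{app}.

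\section{Hessian estimates}\label{sec:hess}

In the rest of the paper we write $\rho=|\nabla u|$, and $\nu=\nabla u/\rho$ where $\rho>0$. Matrices carry the Hilbert--Schmidt norm.

\begin{proof}[Proof of Theorem~\ref{thm:hess}]
All volume integrals are restricted to $D$. Fix an open set $U''$ with $U'\Subset U''\Subset U$, and fix $\eta\in C_c^\infty(U'')$ with $0\le\eta\le1$ and $\eta=1$ in $U'$. In case (i) let $g=0$. In case (ii) let
\[
g=\big(h^2+\varepsilon|\Psi(u)|\big)^{1/2},\qquad\Psi(t)=\int_b^t|f(s)|\,ds,
\]
where $\varepsilon>0$ will be chosen in Step 1 and $b\in\R$ in Step 4. Define
\[
\xi=\max\{\rho,g\},\qquad
\cA=\begin{cases}\rho|\nabla\nu|&\text{in }\{\rho>g\},\\ |D^2u|&\text{in }\{\rho\le g\}.\end{cases}
\]
The function $\xi$ is continuous and belongs to $H^1$. In $\{\rho>g\}$, the function $\cA$ is the quantity of Sternberg and Zumbrun~\cite{SZ}, and it equals the norm of $(I-\nu\otimes\nu)D^2u$. Let $u_{\nu\nu}=D^2u\,\nu\cdot\nu$. The symmetry of $D^2u$ and the equation give
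\begin{equation}\label{rankone}
|D^2u-u_{\nu\nu}\,\nu\otimes\nu|\le2\cA,\qquad
\big||\nu|_A^2u_{\nu\nu}+f(u)\big|\le C(\cA+\rho)\qquad\text{a.e. in }\{\rho>g\}.
\end{equation}

\step{1}{We show that}
\begin{equation}\label{sz}
\int\cA^2\eta^2\le C\int\xi|D^2u|\,\eta+C\int_{U''}\xi^2 .
\end{equation}

In $\{\rho>g\}$ we have $\sum_m|\nabla u_m|_A^2-|\nabla\xi|_A^2=\rho^2\sum_m|\nabla\nu_m|_A^2\ge c_0\cA^2$. Almost everywhere in $\{\rho\le g\}$ we have $\nabla\xi=\nabla g$. This vector vanishes in case (i). In case (ii) it satisfies
\[
|\nabla g|\le\frac{\varepsilon|f(u)|\rho}{2g}\le\varepsilon|f(u)|\le C\varepsilon(|D^2u|+\rho)\qquad\text{a.e. in }\{\rho\le g\}.
\]
Fixing $\varepsilon$ small, we obtain, almost everywhere,
\begin{equation}\label{kato}
|\nabla\xi|\le C(|D^2u|+\xi),\qquad\sum_m|\nabla u_m|_A^2-|\nabla\xi|_A^2\ge\frac{c_0}2\cA^2-C\xi^2 .
\end{equation}

Now set
\[
\cc=\xi-\kappa u_n,\qquad\Phi=\nabla u+\kappa(u_n-2\xi)e_n .
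\]
If $\kappa=1$, we are in case (i), and $u\ge0$ gives $\nabla u=\xi e_n$ on $\partial D\cap U$. Hence $\cc$ and $\Phi$ vanish there. In both cases, expanding the squares gives
\begin{equation}\label{alg}
\begin{gathered}
\cc^2=\nabla u\cdot\Phi+\xi^2-\rho^2,\\
\sum_mA\nabla u_m\cdot\nabla\Phi_m-|\nabla\cc|_A^2=\sum_m|\nabla u_m|_A^2-|\nabla\xi|_A^2 .
\end{gathered}
\end{equation}
Differentiating the equation in the sense of distributions, we have for $m=1,\dots,n$
\begin{equation}\label{lin}
\int\big(A\nabla u_m+(\partial_mA)\nabla u\big)\cdot\nabla\varphi=\int f'(u)u_m\varphi\qquad\text{for all }\varphi\in H^1_0(D\cap U).
\end{equation}
The product $f'(u)(\xi^2-\rho^2)$ vanishes in case (i) and is at least $-K\xi^2$ in case (ii). Thus, stability with the test function $\cc\eta$, together with~\eqref{lin} for $\varphi=\Phi_m\eta^2$, yields
\[
\sum_m\int\big(A\nabla u_m+(\partial_mA)\nabla u\big)\cdot\nabla(\Phi_m\eta^2)\le\int|\nabla(\cc\eta)|_A^2+C\int\xi^2\eta^2 .
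\]
We expand both sides. The terms that are quadratic in $\nabla u_m$, $\nabla\Phi$, and $\nabla\cc$ are handled by~\eqref{alg} and~\eqref{kato}. All the others are bounded by the right-hand side of~\eqref{sz}, because $|\cc|+|\Phi|\le C\xi$ and $|\nabla\cc|+|\nabla\Phi|\le C(|D^2u|+\xi)$. This proves~\eqref{sz}.

By~\eqref{sz} and Young's inequality, for any number $M\ge\int_{U''}\xi^2$ we have the implication
\begin{equation}\label{close}
\int\xi|D^2u|\eta\le C\int\xi\cA\eta+CM\quad\Longrightarrow\quad\int\xi|D^2u|\eta+\int\cA^2\eta^2\le CM .
\end{equation}

\step{2}{We prove {\rm(i)}.}

Here $\xi=\rho$. By~\eqref{rankone}, in $\{\rho>0\}$ we have $u_{\nu\nu}\le C(\cA+\rho+\sigma)$ and $|\dv(\rho\nabla u)-2\rho u_{\nu\nu}|\le C\rho\cA$. Therefore
\[
\rho|D^2u|\le-\tfrac12\dv(\rho\nabla u)+C\rho(\cA+\rho+\sigma)\qquad\text{a.e.}
\]
We multiply by $\eta$ and integrate by parts. If $\kappa=1$, this produces the boundary term $\frac12\int_{\partial D}\rho^2\eta$. To estimate it, we use the identity
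\[
\dv\Big(\big(|\nabla u|_A^2-2F(u)\big)e_n-2u_nA\nabla u\Big)=(\partial_nA)\nabla u\cdot\nabla u .
\]
On $\partial D$, the last component of this vector field is $-|e_n|_A^2\rho^2$. Testing with $\eta$ gives $\int_{\partial D}\rho^2\eta\le C\int_{U''}(\rho^2+|F(u)|)$. Hence~\eqref{close} applies with $M=\int_{U''}(\rho^2+\kappa|F(u)|+\sigma^2)$, and (i) follows.

\step{3}{In case {\rm(ii)}, we show that for every $b\in\R$}
\begin{equation}\label{withb}
\int_{U'}\rho|D^2u|+\int_{U'\cap\{\rho\le h\}}|D^2u|^2\le C\int_{U''}\big(\rho^2+h^2+|\Psi(u)|\big).
\end{equation}

Consider the $H^1$ vector field $Y=\Psi(u)\nabla u/\xi$. We have $|Y|\le|\Psi(u)|\le\xi^2/\varepsilon$ and
\[
\dv Y=|f(u)|\rho^2/\xi+\Psi(u)\dv(\nabla u/\xi).
\]
In $\{\rho>g\}$ this gives $\dv Y\ge\xi|f(u)|-C\xi\cA$, while $|D^2u|\le C_1|f(u)|+C(\cA+\xi)$ by~\eqref{rankone}. In $\{\rho\le g\}$ it gives $\dv Y\ge-C\xi(\cA+\xi)$ by~\eqref{kato}, while $|D^2u|=\cA$. Thus
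\[
\xi|D^2u|\le C_1\dv Y+C\xi(\cA+\xi)\qquad\text{a.e. in }U.
\]
Multiplying by $\eta$ and integrating, we see that~\eqref{close} applies with $M=\int_{U''}\xi^2$. Since $\{\rho\le h\}\subset\{\rho\le g\}$, we obtain~\eqref{withb}.

\step{4}{Choice of $b$ and conclusion.}

Let $N=\|\nabla u\|_{L^2(U)}$, which we may assume to be positive. We claim that some $b$ satisfies
\begin{equation}\label{goodb}
\|u-b\|_{L^2(U)}+|f(b)|\le C(N+\sigma).
\end{equation}
Let $b_0$ be a median of $u$ in $U''$. By Poincar\'e's inequality, $\|u-b_0\|_{L^2(U)}\le CN$. If $f$ has a zero in $[b_0-N,b_0+N]$, we take $b$ to be that zero.

Otherwise we take $b=b_0$. Replacing $u$ by $-u$ and $f(t)$ by $-f(-t)$ if necessary, we may assume that $f>0$ in $[b-N,b]$. We may also assume that $f(b)>\sigma$. Let $\chi(t)=\min\{1,(t-b+N)_+/N\}$, and let $\psi\in C_c^\infty(U)$ satisfy $0\le\psi\le1$ and $\psi=1$ in $U''$. The function $f(u)\chi(u)$ is nonnegative, and it is at least $f(b)-\sigma$ in $\{u\ge b\}$. Hence
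\[
\tfrac12|U''|\,\big(f(b)-\sigma\big)\le\int f(u)\chi(u)\psi=\int A\nabla u\cdot\nabla\big(\chi(u)\psi\big)\le CN,
\]
which proves~\eqref{goodb}.

For $b\le s\le t$ we have $f(b)-\sigma\le f(s)\le f(t)+\sigma$, so $|f(s)|\le f(t)+2|f(b)|+3\sigma$. Arguing symmetrically for $t\le b$, we find
\[
|\Psi(t)|\le(t-b)f(t)+|t-b|\big(2|f(b)|+3\sigma\big)\qquad\text{for all }t\in\R.
\]
Testing the equation with $(u-b)\psi$ and using~\eqref{goodb}, we obtain $\int_{U''}|\Psi(u)|\le C(N^2+\sigma^2)$. Together with~\eqref{withb}, this proves (ii).
\end{proof}

\section{Energy estimate}\label{sec:energy}

From now on we assume~\eqref{super} and either (P) or (S), and we write $k=\ind(u)$. The letters $c$ and $C$ denote positive structural constants. By~\cite[Theorem 9.15]{GT}, $u\in W^{2,s}(\Omega)$ for all $s<\infty$, and hence $u\in C^1(\overline\Omega)$. The index enters only through the following fact:
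\begin{equation}\label{pigeon}
\text{$u$ is stable in at least one of any $k+1$ disjoint open subsets of $\Omega$.}
\end{equation}

By~\eqref{super}, we have $F(t)\ge|t/t_0|^q/K$ for $|t|\ge t_0$. Thus, for all $t$ (all $t\ge0$ in case (P)),
\begin{equation}\label{fall}
F(t)\ge-C,\qquad qF(t)\le tf(t)+C,\qquad c\big(|F(t)|+|t|^q\big)\le tf(t)+C .
\end{equation}
In case (P) we also have $f(u)\ge-K$. In case (S) we have $f'\ge-K$ and $t^2f'(t)\ge(1+\mu)tf(t)-C$ in $\R$, and $f$ differs from a nondecreasing function by at most $Kt_0$.

For $D=\R^n$ or $D=\R^n_+$, we write $D_r=D\cap B_r$ and $D_{s,r}=D\cap\{s<|x|<r\}$. We say that $u$ is a \emph{normalized solution in $D_R$} if the following conditions hold:
\begin{itemize}
\item $u\in W^{2,2}(D_R)\cap C^1(\overline{D_R})$ solves the equation in $D_R$ and vanishes on $\partial D\cap B_R$, and $u\ge0$ in case (P);
\item $A(0)=I$, and the ellipticity constants of $A$ and its $C^{0,1}$ norm (its $C^{1,1}$ norm in case (S)) obey structural bounds;
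\item $R\le R_0$, where $R_0\le1$ is a small structural constant, which will be decreased finitely many times.
\end{itemize}

Every point of $\overline\Omega$ is the center of a chart in which $u$ is normalized. At $y\in\Omega$ we use the map $x\mapsto y+A(y)^{1/2}x$, with $D=\R^n$ and $R=c\dist(y,\partial\Omega)$. At $y\in\partial\Omega$ we write the boundary as a graph $x_n=\phi(x')$ and flatten it by $x\mapsto(x',x_n-\phi(x'))$. We then apply a linear map that takes the new matrix at the origin to $I$, followed by a rotation. Here $D=\R^n_+$ and $R=R_0$. These charts are uniformly bi-Lipschitz and have constant Jacobian. Therefore they preserve the form of the equation, the nonlinearity, and stability.

For a normalized solution and $0<r\le R$, we define
\[
G(r)=1+r^{2-n}\int_{D_r}\big(\rho^2+r^{-2}u^2\big).
\]
Since $n\ge3$, Hardy's inequality gives $\int_{D_r}|x|^{-2}u^2\le C\int_{D_r}(\rho^2+r^{-2}u^2)$. Consequently,
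\begin{equation}\label{trivial}
G(s)\le C(r/s)^{n-2}G(r)\qquad\text{for }0<s\le r\le R.
\end{equation}

We will use Rellich's identity in the following form. If $M$ is a symmetric Lipschitz matrix field and $\omega$ is Lipschitz with compact support in $B_R$, then
\begin{multline}\label{rellich}
2\int_{D}M\nabla u\cdot\nabla\big((x\cdot\nabla u)\,\omega\big)
=\int_{D}\Big\{2(x\cdot\nabla u)M\nabla u\cdot\nabla\omega\\
-\big((n-2)\omega+x\cdot\nabla\omega\big)M\nabla u\cdot\nabla u-\omega\,(x\cdot\nabla M)\nabla u\cdot\nabla u\Big\}.
\end{multline}
No boundary term appears, because $x$ is tangent to $\partial D$.

The next lemma says that the energy in a ball is controlled by the values of $u$ in an outer shell. It does not require stability.

\begin{lemma}\label{lem:poho}
Let $u$ be a normalized solution in $D_R$. Let $\omega\ge0$ be Lipschitz, radially nonincreasing, and compactly supported in $B_R$.

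Then
\begin{equation}\label{poho}
\int_D\rho^2\omega\le C\int_D\big(|x|\rho^2+|u|\rho+|x|\big)|\nabla\omega|+C\int_D\omega .
\end{equation}
In particular, for $0<r\le R$,
\begin{equation}\label{shell}
G(r)\le C\Big(1+r^{2-n}\int_{D_{r/2,r}}\big(\rho^2+r^{-2}u^2\big)\Big).
\end{equation}
\end{lemma}

\begin{proof}
For $M=A$, the left-hand side of~\eqref{rellich} equals $-2\int_DF(u)(n\omega+x\cdot\nabla\omega)$. Since $F\ge-C$ and $x\cdot\nabla\omega\le0$, it follows that
\[
(n-2)\int_D|\nabla u|_A^2\omega\le2n\int_DF(u)\omega+CR_0\int_D\rho^2\omega+C\int_D|x|(\rho^2+1)|\nabla\omega| .
\]
Testing the equation with $u\omega$ and using~\eqref{fall}, we also have
\[
q\int_DF(u)\omega\le\int_D|\nabla u|_A^2\omega+C\int_D\big(|u|\rho|\nabla\omega|+\omega\big).
\]
As $2n/q<n-2$, these two inequalities give~\eqref{poho} for $R_0$ small. To obtain~\eqref{shell}, choose $\omega=1$ in $B_{r/2}$ with support in $B_r$, and use the Poincar\'e inequality $\int_{D_r}u^2\le C\int_{D_{r/2,r}}u^2+Cr^2\int_{D_r}\rho^2$.
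\end{proof}

We now record the form in which Theorem~\ref{thm:hess}(i) will be applied. For $s\le1$, the function $v=u(z+s\,\cdot)$ solves an equation with nonlinearity $s^2f$ in part of $D'=(D-z)/s$. Assume (P), and suppose that $v$ is a stable solution in $D'\cap U$. We apply the theorem with $\sigma=Ks^2$ in a set lying between $U'$ and $U$. We then bound the integral of $s^2|F(v)|$ by means of~\eqref{fall}, testing the equation with $v$ times a cut-off. The result is
\begin{equation}\label{hessP}
\int_{D'\cap U'}|\nabla v||D^2v|\le C\int_{D'\cap U}\big(|\nabla v|^2+\kappa v^2\big)+Cs^2 ,
\end{equation}
where $C$ also depends on $U'$ and $U$.

Let $\ell=q/(q-2)$. Note that $2\ell<n$ by~\eqref{super}.

\begin{lemma}\label{lem:univ}
Let $u$ be a normalized solution in $D_R$. Assume that $B_{4r}(y)\subset B_R$ and that $u$ is stable in $D\cap B_{4r}(y)$.

Then
\[
\int_{D\cap B_r(y)}\big(\rho^2+r^{-2}u^2\big)\le Cr^{n-2\ell}.
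\]
\end{lemma}

\begin{proof}
Take any ball $B_{2s}(z)\subset B_{4r}(y)$, and write $E_t=D\cap B_{ts}(z)$.

\step{1}{We show that, for every $\delta\in(0,1)$,}
\begin{equation}\label{cacc}
\int_{E_1}\rho^2\le\delta\int_{E_2}\rho^2+C_\delta\Big(s^{-2}\int_{E_{3/2}}u^2+s^n\Big).
\end{equation}

In case (P), we cover $E_1$, up to a null set, by disjoint cubes of side $s/(4\sqrt n)$ contained in $E_{5/4}$. We apply Proposition~\ref{prop:interp} in each cube, and then~\eqref{hessP} with $U'=B_{5/4}$ and $U=B_{3/2}$. This gives~\eqref{cacc}.

In case (S), let $\eta\in C_c^\infty(B_{3s/2}(z))$ be a standard cut-off with $\eta=1$ in $B_s(z)$. Stability and the equation give
\[
\int_Df'(u)u^2\eta^2\le\int_D|\nabla(u\eta)|_A^2=\int_D\big(uf(u)\eta^2+u^2|\nabla\eta|_A^2\big).
\]
Hence $\mu\int_Duf(u)\eta^2\le C\int_D(u^2|\nabla\eta|^2+\eta^2)$. Inserting this in the equality above, we get~\eqref{cacc}.

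\step{2}{We show that, for every $\tau\in(0,1)$,}
\begin{equation}\label{l2}
s^{-2}\int_{E_{3/2}}u^2\le\tau\int_{E_2}\rho^2+C_\tau s^{n-2\ell}.
\end{equation}

Let $\psi\in C_c^\infty(B_{2s}(z))$ be a standard cut-off with $\psi=1$ in $B_{3s/2}(z)$. Testing the equation with $u\psi^{2\ell}$ and using~\eqref{fall}, we find
\[
\int_D|u|^q\psi^{2\ell}\le C\int_{E_2}\rho^2+Cs^{-2}\int_Du^2\psi^{2\ell-2}+Cs^n .
\]
Since $(\ell-1)q=2\ell$, Young's inequality gives $s^{-2}u^2\psi^{2\ell-2}\le\tau|u|^q\psi^{2\ell}+C_\tau s^{-2\ell}$ for all $\tau>0$. Using it once, we obtain $\int_D|u|^q\psi^{2\ell}\le C\int_{E_2}\rho^2+Cs^{n-2\ell}$. Using it again, we obtain~\eqref{l2}.

\step{3}{Conclusion.}

By~\eqref{cacc} and~\eqref{l2}, and since $n>2\ell$, for every $\delta\in(0,1)$ we have
\[
\int_{E_1}\rho^2\le\delta\int_{E_2}\rho^2+C_\delta r^{n-2\ell}.
\]
Lemma~\ref{lem:simon} now gives $\int_{D\cap B_{2r}(y)}\rho^2\le Cr^{n-2\ell}$. The bound for $u^2$ follows from~\eqref{l2} with $z=y$ and $s=r$.
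\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
We can cover $\Omega$ by the images of the sets $D_{R/2}$ under a structural number of charts, each with $R\ge c$. It is therefore enough to work in one such chart.

Divide $D_{R/2,R}$ into $k+1$ concentric shells of width $w=R/(2k+2)$. By~\eqref{pigeon}, $u$ is stable in one of them. Let $\Sigma$ be the middle third of that shell. We cover $\Sigma$ by at most $Cw^{1-n}$ balls of radius $w/12$ centered in $\Sigma$. Lemma~\ref{lem:univ} applies in each of them and gives
\[
\int_\Sigma(\rho^2+u^2)\le Cw^{1-2\ell}.
\]
Now use~\eqref{poho} with $\omega$ decreasing linearly from $1$ to $0$ across $\Sigma$. We obtain
\[
\int_{D_{R/2}}\rho^2\le Cw^{-2\ell}\le C(1+k)^{2\ell}.\qedhere
\]
\end{proof}

\section{Estimate across stable annuli}\label{sec:annuli}

For $n\le9$ we set $\vartheta=0$. For $n\ge10$, assumption~\eqref{growth} allows us to fix a structural exponent $\vartheta$ with
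\begin{equation}\label{theta}
0\le\vartheta_n<\vartheta<\min\Big\{n-2,\ \frac4{p-1}\Big\}.
\end{equation}
The purpose of this section is to prove the following estimate, whose constant does not depend on $R/s$.

\begin{proposition}\label{prop:neck}
Let $u$ be a normalized solution in $D_R$ that is stable in $D_{s,R}$, where $0<s<R$.

Then
\[
s^\vartheta G(s)\le CR^\vartheta G(R),
\]
where $C$ is a structural constant.
\end{proposition}

Let $u_r=x\cdot\nabla u/|x|$ denote the radial derivative, and define
\[
e(r)=r^{2-n}\int_{D_{r/2,r}}\rho^2,\qquad d(r)=r^{2-n}\int_{D_{r/2,r}}u_r^2,\qquad\hat e(r)=e(r/2)+e(r)+e(2r).
\]
In case (P), if $u$ is stable in $D_{r/4,2r}$, then~\eqref{hessP} gives
\begin{equation}\label{hessdyadic}
r^{3-n}\int_{D_{r/2,r}}\rho|D^2u|\le C\big(\hat e(r)+r^2\big).
\end{equation}
Here we have used Poincar\'e's inequality when $\kappa=1$.

We first show that, in interior annuli, the radial derivative controls the full gradient. For the Laplacian and $f\ge0$, this is an annular version of~\cite[Lemma 3.1]{CFRS}. Case (S) requires a different way of identifying the limit.

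\begin{lemma}\label{lem:radial}
For every $\delta>0$ there are $C_\delta,R_\delta>0$, depending only on $\delta$ and on structural constants, with the following property. Let $D=\R^n$ and $r\le R_\delta$, and let $u$ be a normalized solution in $D_{2r}$ that is stable in $D_{r/4,2r}$.

Then
\[
e(r)\le\delta\,\hat e(r)+C_\delta\big(d(r)+r^2\big).
\]
\end{lemma}

\begin{proof}
Suppose that the claim fails for some $\delta$. For each $m\in\mathbb N$, choose a counterexample with $C_\delta=m$ and $r\le1/m$. Subtract from $u(r\,\cdot)$ its mean in $O=\{1/2<|x|<1\}$, divide by $e(r)^{1/2}$, and call the result $v^m$. Then
\[
\int_O|\nabla v^m|^2=1,\qquad\int_O(v^m_r)^2\le\frac1m,\qquad\int_{\{1/4<|x|<2\}}|\nabla v^m|^2\le\frac C\delta,
\]
and $r^2/e(r)\le1/m$. Moreover, $-\dv(A^m\nabla v^m)=f_m(v^m)$, where $A^m\to I$ in $C^{0,1}$. In case (P) we have $f_m(v^m)\ge-\sigma_m$, where $\sigma_m=Cr^2e(r)^{-1/2}\to0$. In case (S) we have $f_m'\ge-K$, and $f_m$ differs from a nondecreasing function by at most $\sigma_m$.

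By~\eqref{hessdyadic} in case (P), and by Theorem~\ref{thm:hess}(ii) in case (S), the fields $|\nabla v^m|\nabla v^m$ are bounded in $W^{1,1}(O)$. Hence a subsequence of them converges in $L^1(O)$. Since the map $z\mapsto|z|^{-1/2}z$ is $\frac12$-H\"older continuous, we may assume that $v^m\to v$ strongly in $H^1(O)$ and almost everywhere. The limit satisfies
\[
\int_O|\nabla v|^2=1\qquad\text{and}\qquad v_r=0 .
\]
It suffices to prove that $\Delta v\le0$. Indeed, $v$ is then a superharmonic function on the sphere, hence constant, which is a contradiction.

In case (P), the inequality $\Delta v\le0$ follows by passing to the limit in the equation.

In case (S), let $E\subset O$ be measurable and let $h\ge1$. We split $E$ according to whether $|\nabla v^m|>h$ or not. Theorem~\ref{thm:hess}(ii), used with parameters $1$ and $h$ respectively, gives
\[
\int_E|D^2v^m|\le C(\delta)\big(h^{-1}+h|E|^{1/2}\big).
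\]
Thus the Hessians are equi-integrable. It follows that $v\in W^{2,1}(O)$ and that $f_m(v^m)\rightharpoonup-\Delta v$ weakly in $L^1(O)$.

By Helly's theorem, we may assume that $f_m$ converges pointwise to a nondecreasing function $f_\infty\colon\R\to[-\infty,\infty]$. Let $T$ be the countable set of its discontinuities. By monotonicity, $f_m(v^m)\to f_\infty(v)$ a.e. in $\{v\notin T\}$. Hence $-\Delta v=f_\infty(v)$ a.e. in that set. On the other hand, $D^2v=0$ a.e. in $\{v\in T\}$. Therefore $\Delta v$ agrees a.e. with a function of $v$, and so it is homogeneous of degree $0$. Since $v_r=0$, it is also homogeneous of degree $-2$. We conclude that $\Delta v=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:neck}]
Let $r_j=2^{-j-2}R$ for $j\ge-2$, and let $J$ be the largest integer with $r_{J+2}\ge s$. Then $u$ is stable in $D_{r_{J+2},r_{-2}}$. By~\eqref{trivial}, we may assume that $J$ exceeds any given structural constant. We write $e_j=e(r_j)$, $d_j=d(r_j)$, $\hat e_j=\hat e(r_j)$, and
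\[
G_+=G(R),\qquad G_-=G(r_J).
\]
Note that
\begin{equation}\label{ends}
e_{-2}+e_{-1}\le CG_+,\qquad e_J+e_{J+1}+G(s)\le CG_- .
\end{equation}
In particular, it suffices to prove that $G_-\le C2^{\vartheta J}G_+$.

Let $\beta=n-\frac32$ and $\gamma\in[-\frac12,n-2]$. For an index $0\le i\le J-1$, define
\[
\Gamma(r)=\begin{cases}\gamma&\text{if }r>r_i,\\ \beta&\text{if }r\le r_i,\end{cases}
\qquad\omega(r)=\Big(\frac r{r_i}\Big)^{\Gamma(r)},\qquad\omega_j=\omega(r_j),
\]
and
\[
Z_i=\omega_0G_++\omega_JG_-=2^{\gamma i}G_++2^{-\beta(J-i)}G_- .
\]
Consecutive weights $\omega_j$ are comparable. Finally, let
\[
P_\Gamma=\Gamma\rho^2+\frac{a(8-a)}4\,u_r^2,\qquad\text{where }a=n-2-\Gamma .
\]
Since $n\ge3$, we have $P_\beta=(n-\frac32)\rho^2-\frac{17}{16}u_r^2\ge\frac7{16}\rho^2$. All sums below run over $0\le j\le J-1$, subject to any further restriction indicated.

\step{1}{We show that, with $C$ independent of $i$ and $\gamma$,}
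\begin{equation}\label{weighted}
\int_{D_{r_J,r_0}}P_{\Gamma(|x|)}\,|x|^{2-n}\omega(|x|)\le CZ_i+C\sum_jr_j\omega_je_j .
\end{equation}

Let $\cc=x\cdot\nabla u$, which vanishes on $\partial D$, and let $A'=x\cdot\nabla A$. We use $x_m\varphi$ as test function in~\eqref{lin} and sum over $m$. This gives
\[
\int_D\big(A\nabla\cc\cdot\nabla\varphi-f'(u)\cc\varphi\big)=\int_D(2A-A')\nabla u\cdot\nabla\varphi\qquad\text{for all }\varphi\in H^1_0(D_R).
\]
Let $\eta=|x|^{(2-n)/2}\omega(|x|)^{1/2}\zeta(|x|)$, where $\zeta$ equals $1$ in $[r_J,r_0]$, vanishes outside $[r_{J+1},r_{-1}]$, and is affine on the two remaining intervals. Taking $\varphi=\cc\eta^2$ and using stability, we find
\begin{equation}\label{Qc}
0\le Q(\cc\eta)=\int_D\cc^2|\nabla\eta|_A^2+\int_D(2A-A')\nabla u\cdot\nabla(\cc\eta^2).
\end{equation}
In $D_{r_{j+1},r_j}$ we have $\eta^2+|x|^2|\nabla\eta|^2\le Cr_j^{2-n}\omega_j$.

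We apply~\eqref{rellich}, with $M=A$ and weight $\eta^2$, to the term containing $2A$. Then we replace $A$ by $I$ in the resulting expression and in the first integral of~\eqref{Qc}. Since $|A-I|+|A'|\le C|x|$, the errors in $D_{r_{j+1},r_j}$ are at most $Cr_j\omega_je_j$.

It remains to treat the term of~\eqref{Qc} containing $A'$. In case (S) we have $|A'|+|x\cdot\nabla A'|\le C|x|$, so~\eqref{rellich} with $M=A'$ produces errors of the same size. In case (P) we use instead $|\nabla\cc|\le\rho+|x||D^2u|$ and the Hessian estimate~\eqref{hessdyadic}. The contribution of $D_{r_{j+1},r_j}$ is then at most $Cr_j\omega_j(\hat e_j+r_j^2)$, for $-1\le j\le J$.

Since $\omega_j\le C2^{j/2}\omega_0$ and $G_+\ge1$, the terms $\omega_jr_j^3$ add up to at most $CZ_i$. Using also~\eqref{ends}, we arrive in both cases at
\[
\int_D\Big\{\rho^2\big((n-2)\eta^2+x\cdot\nabla\eta^2\big)-2\cc\,\nabla u\cdot\nabla\eta^2-\cc^2|\nabla\eta|^2\Big\}\le CZ_i+C\sum_jr_j\omega_je_j .
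\]
In $D_{r_J,r_0}$ we have $x\cdot\nabla\eta^2=-a\eta^2$, so the integrand equals $P_\Gamma\eta^2$. By~\eqref{ends}, the two annuli where $\zeta$ is not constant contribute at most $CZ_i$ in absolute value. This proves~\eqref{weighted}.

\step{2}{We show that}
\begin{equation}\label{ei}
e_i\le CZ_i\qquad\text{for }0\le i\le J-1,
\end{equation}
\textit{with the following choice of $\gamma$, in which $\alpha>0$ is a structural constant:}
\[
\gamma=\begin{cases}\vartheta&\text{if }n\ge10,\\ 0&\text{if }n\le9\text{ and }D=\R^n_+,\\ -\alpha&\text{if }n\le9\text{ and }D=\R^n.\end{cases}
\]

Suppose first that $n\ge10$. By~\eqref{theta}, we have $\gamma>0$ and $0<a<2+2\sqrt{n-1}$ for $a=n-2-\gamma$. Hence
\[
\gamma+\frac{a(8-a)}4=n-2+a-\frac{a^2}4>0,
\]
and therefore $P_\gamma\ge c\rho^2$. The left-hand side of~\eqref{weighted} is then at least $c\sum_j\omega_je_j$. For $R_0$ small we can absorb the last sum, and~\eqref{ei} follows because $\omega_i=1$.

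Suppose next that $n\le9$ and $D=\R^n_+$. Then $P_0\ge0$, and the left-hand side of~\eqref{weighted} is at least $c\sum_{j\ge i}\omega_je_j$. Absorbing the terms with $j\ge i$, we get
\[
e_i\le C_1Z_i+C_1\sum_{j<i}r_je_j .
\]
Here $Z_i$ is increasing in $i$, and $\sum_jr_j\le R_0$. If $2C_1R_0\le1$, induction on $i$ gives $e_i\le2C_1Z_i$.

Finally, suppose that $n\le9$ and $D=\R^n$. For $0<\alpha\le\frac12$, the number $a=n-2+\alpha$ lies in $[1,\frac{15}2]$. Thus $P_\Gamma\ge c\,u_r^2-\alpha\rho^2$ for both values of $\Gamma$, and~\eqref{weighted} gives
\[
\sum_j\omega_jd_j\le CZ_i+C(\alpha+R_0)\sum_j\omega_je_j ,
\]
with $C$ independent of $\alpha$. On the other hand, if $R_0\le R_\delta$, then Lemma~\ref{lem:radial} and~\eqref{ends} give
\[
\sum_j\omega_je_j\le C\delta\sum_j\omega_je_j+C_\delta\Big(\sum_j\omega_jd_j+Z_i\Big).
\]
We fix first $\delta$, and then $\alpha$ and $R_0$, all small. We obtain $\sum_j\omega_je_j\le CZ_i$, which implies~\eqref{ei}.

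\step{3}{We show that}
\begin{equation}\label{Gi}
G(r_i)\le C\big(2^{\vartheta i}G_++2^{-\beta(J-i)}G_-\big)\qquad\text{for }0\le i\le J-1 .
\end{equation}

By~\eqref{shell} and~\eqref{ei}, it is enough to bound $r_i^{-n}\int_{D_{r_{i+1},r_i}}u^2$ by the right-hand side. If $D=\R^n_+$, this quantity is at most $Ce_i$, by Poincar\'e's inequality.

If $D=\R^n$, let $\bar u_j$ be the mean of $u$ in $D_{r_{j+1},r_j}$. The quantity is then at most $C(e_i+\bar u_i^2)$. We have $\bar u_0^2\le CG_+$ and $|\bar u_{j+1}-\bar u_j|^2\le C(e_j+e_{j+1})$. Therefore
\[
|\bar u_i|\le CG_+^{1/2}\sum_{j\le i}2^{\gamma j/2}+CG_-^{1/2}\sum_{j\le i}2^{-\beta(J-j)/2}.
\]
In this case either $\gamma=-\alpha<0$ or $\gamma=\vartheta>0$. Summing the two geometric series, we obtain~\eqref{Gi}.

\step{4}{Conclusion.}

Let $1\le N\le J$. By~\eqref{trivial} and~\eqref{Gi} with $i=J-N$, and since $\beta=n-2+\frac12$,
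\[
G_-\le C2^{(n-2)N}G(r_{J-N})\le C2^{(n-2)N}2^{\vartheta J}G_++C2^{-N/2}G_- .
\]
We fix a structural $N$ with $C2^{-N/2}\le\frac12$ and absorb the last term. This gives $G_-\le C2^{\vartheta J}G_+$, as required.
\end{proof}

\section{Global $L^\infty$ estimate}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first iterate Proposition~\ref{prop:neck} in a single chart. We then join boundary and interior charts to get a bound at all points and scales. Finally, we turn this into a pointwise estimate.

\step{1}{We show that, in each chart in which $u$ is a normalized solution in $D_R$,}
\begin{equation}\label{chart}
r^\vartheta G(r)\le C^{k+1}R^\vartheta G(R)\qquad\text{for }0<r\le R .
\end{equation}

Let $s_0=R$. As long as $s_j>0$, define
\[
s_{j+1}=\inf\{s\in(0,s_j):\ u\text{ is stable in }D_{s,s_j}\}.
\]
This set is nonempty, because $f'(u)$ is bounded and so $u$ is stable in thin shells. Since test functions may be taken with compact support, $u$ is stable in $D_{s_{j+1},s_j}$.

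If $s_{j+1}>0$, then $s_{j+2}<s_{j+1}$, and hence $u$ is not stable in $D_{s_{j+2},s_j}$. If we had $s_{2k+1}>0$, the choices $j=0,2,\dots,2k$ would contradict~\eqref{pigeon}. Thus $s_j=0$ for some $j\le2k+1$. Applying Proposition~\ref{prop:neck} at most $2k+1$ times, we obtain~\eqref{chart}.

\step{2}{In the original variables, set}
\[
\cG(y,r)=1+r^{2-n}\int_{\Omega\cap B_r(y)}\big(\rho^2+r^{-2}u^2\big).
\]
\textit{We show that}
\begin{equation}\label{morrey}
r^\vartheta\cG(y,r)\le C^{k+1}\qquad\text{for all }y\in\overline\Omega\text{ and }0<r\le2\diam\Omega .
\end{equation}

If $r$ is bounded below by a structural constant, this follows from Theorem~\ref{thm:energy} and Poincar\'e's inequality. Since the charts are uniformly bi-Lipschitz, \eqref{chart} extends the bound to all $r$ when $y\in\partial\Omega$.

Now let $y\in\Omega$, let $y_0$ be a nearest point of $\partial\Omega$, and let $d=|y-y_0|$. For $d\le r\le\diam\Omega$ we have $\cG(y,r)\le2^n\cG(y_0,2r)$, and the boundary case applies. For $r<d$, we use~\eqref{chart} in the interior chart at $y$. It gives $r^\vartheta\cG(y,r)\le C^{k+1}d^\vartheta\cG(y,d)$, and~\eqref{morrey} follows with a larger $C$.

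\step{3}{Conclusion.}

If $n\le9$, then $\vartheta=0$. Letting $r\to0$ in~\eqref{morrey}, we obtain $u(y)^2\le C^{k+1}$ for all $y\in\Omega$.

If $n\ge10$, let $S=\|u\|_{L^\infty(\Omega)}=|u(y)|$. We may assume that $S\ge1$, so that $|f(u)|\le CS^p$ by~\eqref{growth}. The local maximum principle up to the boundary~\cite[Theorem 8.25]{GT} and~\eqref{morrey} give, for $0<r\le\diam\Omega$,
\[
S\le C\Big(r^{-n}\int_{\Omega\cap B_r(y)}u^2\Big)^{1/2}+Cr^2S^p\le C^{k+1}r^{-\vartheta/2}+Cr^2S^p .
\]
We choose $r^2=cS^{1-p}$ with $c$ small and absorb the last term. This gives $S\le C^{k+1}S^{\vartheta(p-1)/4}$. Since $\vartheta(p-1)<4$ by~\eqref{theta}, we obtain~\eqref{main}.
\end{proof}

\appendix

\section{An interpolation inequality and an absorption lemma}\label{app}

The two results below were used in Lemma~\ref{lem:univ}. Both are also stated in the appendices of~\cite{Erneta}. The first is due to Cabr\'e for $C^2$ functions, and it extends to $W^{2,2}$ by density.

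\begin{proposition}[\cite{Cabre}]\label{prop:interp}
Let $E=(0,1)^n$ and $v\in W^{2,2}(E)$. There is a constant $C=C(n)$ such that, for all $\delta\in(0,1)$,
\[
\int_E|\nabla v|^2\le C\Big(\delta\int_E|\nabla v||D^2v|+\delta^{-2}\int_Ev^2\Big).
\]
\end{proposition}

The second is a special case of a lemma of Simon.

\begin{lemma}[\cite{Simon}]\label{lem:simon}
There are constants $\delta,C>0$, depending only on $n$, with the following property. Let $M>0$, and let $\mathfrak m$ be a finite Borel measure on $B_{2r}(y)$ such that
\[
\mathfrak m(B_s(z))\le\delta\,\mathfrak m(B_{2s}(z))+M\qquad\text{whenever }B_{2s}(z)\subset B_{2r}(y).
\]
Then $\mathfrak m(B_r(y))\le CM$.
\end{lemma}

\end{document}
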